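\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\DD{\mathbb{D}}
\newcommand\OK{\mathcal{O}_K}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cB{\mathcal{B}}
\newcommand\cX{\mathcal{X}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fS{\mathfrak{S}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ms[1]{\langle #1\rangle}
\newcommand\Mod[1]{\ (\mathrm{mod}\ #1)}
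\DeclareMathOperator\Res{Res}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\disc{disc}

\title[Prime elements of small height]{Prime elements of small height in number fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a prime number theorem for the prime elements of a number field, in the range of Linnik's theorem and uniformly in the degree. It shows that every number field contains an integer of prime norm whose conjugates are bounded by a fixed power of twice the root discriminant. It also shows that every monic irreducible polynomial has prime resultant with a polynomial whose coefficients are polynomially bounded. In particular, the key generation of Smart and Vercauteren for $x^n+1$ runs in expected polynomial time, unconditionally.
\end{abstract}

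\maketitle

\section{Introduction}

We count the prime elements of a number field that lie in a given residue class and a given region, with constants that do not depend on the field or on its degree. We first describe the consequences for the least prime element and for prime resultants, and then state the counting theorems.

Throughout, $K$ is a number field of degree $n$ and absolute discriminant $D$, and $\rho_K$ is the residue of $\zeta_K$ at $1$. We let $\fq\subseteq\OK$ be a nonzero ideal and $a\in\OK$ a nonzero element coprime to $\fq$. The letter $v$ runs over the archimedean places, $n_v=[K_v:\R]$, and $K_\infty=\prod_vK_v$. We put
\[
N(x)=\prod_v|x_v|^{n_v},\qquad \DD(y,r)=\{x\in K_\infty\colon |x_v-y_v|\le r_v\text{ for all }v\}.
\]
The letter $\pi$, as a variable, denotes an element of $\OK$ for which $N(\pi)$ is a rational prime. Unless indicated otherwise, all constants are absolute and effectively computable.

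\subsection{Applications}

\subsubsection{The least prime element}
Linnik \cite{Linnik} bounded the least prime in a reduced residue class by a fixed power of the modulus. For prime \emph{ideals} in a ray class, Weiss \cite{Weiss} obtained the bound $N\fp\le(2n^nD\,N\fq)^{O(1)}$, and Thorner and Zaman \cite{TZ} proved an asymptotic formula in the same range. Very recently Liu \cite{Liu}, extending work of OpenAI and of Cureton and Thorner, obtained the zero-free half-plane $\re s>7/8$ for all Hecke characters of finite order.

These results control the norm of a prime element but not its height. When the regulator is large, a principal ideal of small norm need not have a small generator. To locate generators one needs Hecke characters of infinite order. For a fixed field this was done by Hecke \cite{Hecke} and Mitsui \cite{Mitsui}, with refinements by Coleman \cite{Coleman} and Kai \cite{Kai}, all with constants depending on $K$. For growing degree, the work of de Boer, Ducas, Pellet-Mary and Wesolowski \cite{BDPW,BPW} assumes the Riemann hypothesis for these characters. We know of no earlier unconditional bound of the following type in which the degree may grow.

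\begin{theorem}\label{thm:least}
There is a constant $L$ such that, for all $K$, $\fq$ and $a$, some $\pi\equiv a\Mod\fq$ satisfies
\[
\max_v|\pi_v|\le\big(2(D\,N\fq)^{1/n}\big)^L .
\]
More generally, let $y\in K_\infty^\times$ and $0<\eta_v\le1$ satisfy $N(y)\ge(e^nD\,N\fq/N(\eta))^L$. Then some $\pi\equiv a\Mod\fq$ satisfies $|\pi_v-y_v|\le\eta_v|y_v|$ for every $v$.
\end{theorem}

The first bound contains no power of $n$. For example, every field in an infinite class field tower contains an integer of prime norm whose conjugates lie in a disc depending only on the tower. For $K=\Q$ the theorem contains the theorems of Linnik and Hoheisel. We have not computed $L$.

\subsubsection{Prime resultants}
Let $F\in\Z[x]$ be monic and irreducible of degree $n$, with root $\theta$, and let $\|F\|$ be the sum of the absolute values of its coefficients. For $\deg G<n$, the resultant $\Res(F,G)=N_{\Q(\theta)/\Q}(G(\theta))$ is a form of degree $n$ in the $n$ coefficients of $G$. Smart and Vercauteren \cite{SV} generate the keys of their homomorphic encryption scheme by drawing $G\equiv1\Mod2$ at random until this resultant is prime, with coefficients of size about $2^{\sqrt n}$. As $n$ grows, theorems for a fixed field do not apply, and the frequency of prime values has been a heuristic.

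Let $k\ge1$, and let $G_0\in\Z[x]$ have degree less than $n$ and satisfy $(\Res(F,G_0),k)=1$. Let $\delta_p$ be the density of those $G$ with $p\nmid\Res(F,G)$ among the polynomials $G\equiv G_0\Mod k$ of degree less than $n$. The Bateman--Horn constant is $\fS=\prod_p\delta_p(1-1/p)^{-1}$. Let $\mathcal N(H)$ count these polynomials $G\equiv G_0\Mod k$ that have coefficients in $[-H,H]$ and for which $|\Res(F,G)|$ is prime.

\begin{theorem}\label{thm:res}
There is a constant $L$ such that the following holds. If $H=(3kn\|F\|)^u$ with $u\ge L$, then $\mathcal N(H)>0$, and
\begin{equation}\label{eq:res}
\mathcal N(H)=\Big(1+O\Big(\frac{\log u}{u}+H^{-(1-\beta)n/2}\Big)\Big)\frac{\fS\,(2H/k)^n}{n\log H}.
\end{equation}
Here $\beta$ is the possible real zero defined in Section~\ref{ssec:pnt}, for $K=\Q(\theta)$ and $\fq=(kF'(\theta))$.
\end{theorem}

The main theorem of the preprint \cite{Liu} gives $\beta\le7/8$, so that the second error term can be deleted for every $F$. None of our proofs uses that result. In the case of most interest in cryptography, a theorem of Stark suffices.

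\begin{corollary}\label{cor:SV}
Let $n\ge2$ be a power of $2$, let $K=\Q(\zeta_{2n})$, and let $H=n^u$ with $u$ larger than an absolute constant. Choose $G\equiv1\Mod2$ uniformly among the polynomials of degree less than $n$ with coefficients in $[-H,H]$. Then $\Res(x^n+1,G)$ is prime with probability
\[
\Big(1+O\Big(\frac{\log u}{u}\Big)\Big)\frac{2}{\rho_K\,n\log H}\ \ge\ \frac1{n^{O(1)}\log H}.
\]
\end{corollary}

\subsection{Prime number theorems}\label{ssec:pnt}
Let $\mathrm{d}x$ be Lebesgue measure on $K_\infty$, doubled at each complex place, so that $\OK$ has covolume $\sqrt D$. Put
\[
\mathrm{d}^\times x=\frac{\mathrm{d}x}{N(x)},\qquad \rho=\rho_K\prod_{\fp\mid\fq}\Big(1-\frac1{N\fp}\Big),\qquad W=\rho\sqrt D\,N\fq .
\]
Consider the real characters of the narrow ray class group modulo $\fq$, including the trivial one. Let $\beta$ be the largest zero in $(1/2,1)$ of any of their $L$-functions, and let $\psi$ be a character to which it belongs. If there is no such zero, all terms involving $\beta$ are omitted. For $x\in K_\infty^\times$ put $\psi_a(x)=\psi((\alpha))$, where $\alpha\equiv a\Mod\fq$ is nonzero and has the same signs as $x$ at the real places.

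\subsubsection{The theorem for smooth weights}
Fix once and for all a smooth even probability density on $\R$ and one on $\mathbb C$, both supported in $|u|\le1/20$. Let $b_v$ be the one on $K_v$. Given $0<\eta_v\le1$, define a probability density $\phi$ on $(K_\infty^\times,\mathrm{d}^\times x)$ by
\[
\phi(\exp u)=\prod_v\eta_v^{-n_v}b_v(u_v/\eta_v)\qquad(|u_v|\le1),
\]
and $\phi=0$ elsewhere. Let $\omega$ be the multiplicative convolution of six copies of $\phi$. Both functions are invariant under $x\mapsto1/x$. On their supports $|x_v-1|\le\eta_v$ and $|\log N(x)|\le\sum_vn_v\eta_v\le n$. Finally put
\[
Q=e^nD\,N\fq/N(\eta).
\]

\begin{theorem}\label{thm:smooth}
There are constants $L,c>0$ such that, if $y\in K_\infty^\times$ and $X=N(y)\ge Q^L$, then
\[
\sum_{\pi\equiv a\Mod\fq}\frac{\log N(\pi)}{N(\pi)}\,\omega\Big(\frac\pi y\Big)=\frac{1+O(\eps)}{W}\int\big(1-\psi_a(x)N(x)^{\beta-1}\big)\,\omega\Big(\frac xy\Big)\dd^\times x,
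\]
where $\eps=\exp\big(-c\log X/(\log Q+\sqrt{\log X})\big)$.
\end{theorem}

The error is relative to the whole main term, so the theorem produces primes however close $\beta$ is to $1$.

\subsubsection{The theorem for convex bodies}
A sharp cutoff costs a factor $n^n$ in $Q$.

\begin{theorem}\label{thm:convex}
There are constants $L,c>0$ such that the following holds. Let $\cB$ be convex, with $\DD(y_0,r)\subseteq\cB\subseteq\DD(0,R)$ and all $r_v>0$. Put $X=N(R)$ and $Q_1=(3n)^nD\,N\fq\,N(R)/N(r)$. If $X\ge Q_1^L$, then
\[
\sum_{\substack{\pi\in\cB\\ \pi\equiv a\Mod\fq}}\log N(\pi)=\frac1W\int_\cB\big(1-\psi_a(x)N(x)^{\beta-1}\big)\dd x+O\Big(\eps_1\frac{\vol\cB}{W}\Big),
\]
where $\eps_1=\exp\big(-c\log X/(\log Q_1+\sqrt{n\log X})\big)$.
\end{theorem}

\begin{remark}
Kai \cite{Kai} obtains this main term for fixed $K$, equal radii $R_v$ and $N\fq\le\exp(c_K\sqrt{\log X})$. He remarks that it is unclear whether Mitsui's theorem holds for general convex subsets of polydiscs with unequal radii. Theorem~\ref{thm:convex} shows that it does. Apply it to $\cB$ if $\cB$ contains a polydisc with radii $e^{-\sqrt{\log X}}R$. Otherwise apply it to $\cB+\DD(0,e^{-\sqrt{\log X}}R)$, which then has volume $O_K(Xe^{-\sqrt{\log X}})$.
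\end{remark}

\section{Discussion of the proofs}

\subsection{Proof of Theorem~\ref{thm:smooth}}
The residue class and the position of a generator are both recorded by one multiplicative map from ideals to an abelian group $\cG$, the Arakelov ray class group. The dimension of $\cG$ is $n$. We therefore cannot afford to lose a constant factor at each place, except in error terms that save a power of the norm.

We use the geometry of $K$ only to prove one such power-saving estimate, a type I estimate obtained by Poisson summation. It depends only on the lower bound for the norm of a nonzero vector in an ideal lattice, as do the smoothing bounds of Peikert and Rosen \cite{PR}. A sieve then shows that the ideals without prime factors of norm at most $z$ are equidistributed in $\cG$. On small primes the sieve can have dimension $n$, so we give a fundamental lemma that needs only a first moment condition.

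Let $Z$ be the Dirichlet series of the sifted ideals, twisted by a character. We pass to primes through
\begin{equation}\label{eq:identity}
-\frac{Z'}{Z}=-Z'+Z'\cdot(Z-1)\cdot\frac1Z .
\end{equation}
The sieve evaluates the first term. In the second we bound $1/Z$ pointwise, and apply Plancherel's identity and the sieve to the other two factors. Thus the number of characters never enters the main estimate.

Matom\"aki, Merikoski and Ter\"av\"ainen \cite{MMT} treat progressions and short intervals through multiplicative maps to abelian groups, and estimate a triple convolution by one pointwise bound, Parseval's identity and a sieve bound at each point of the group. We use the same division of labour. The use of sifted $L$-functions and of a product of three Dirichlet series comes from Koukoulopoulos \cite{Kou} and from Granville, Harper and Soundararajan \cite{GHS}; see also Sachpazis \cite{Sac}, who obtains an asymptotic form of Linnik's theorem over $\Q$ by such methods. When $\beta$ makes the main term small, we sieve $1*\psi$ in place of $1$, following Friedlander and Iwaniec \cite[Chapter 24]{Opera}. This shrinks the errors in proportion.

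\subsection{Proof of Theorem~\ref{thm:least}}
This deduction takes only a few lines.

\begin{proof}[Proof of Theorem~\ref{thm:least} assuming Theorem~\ref{thm:smooth}]
The integral in Theorem~\ref{thm:smooth} is positive, because $N(x)>1$ on the support of the integrand. If $N(y)\ge Q^{L_0}$ with $L_0$ large, then $1+O(\eps)>0$. Hence $\omega(\pi/y)>0$ for some $\pi\equiv a\Mod\fq$, which is the second assertion. For the first, take $\eta_v=1$ and $y_v=Q^{L_0/n}$ for all $v$, and $L=2L_0+1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:convex} and~\ref{thm:res}}
Theorem~\ref{thm:convex} follows by integrating Theorem~\ref{thm:smooth} over $y$. For Theorem~\ref{thm:res} we apply it to the image in $K_\infty$ of the cube of coefficients. This image can be exponentially thin in some directions. Only the products $N(r)$ and $N(R)$ matter, however, and these are controlled by the discriminant and the Mahler measure of $F$.

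\section{Notation and preliminaries}

The letter $C$ denotes a large constant that may change from line to line. Since $Q\ge e^n$, factors $C^n$ can be absorbed into $Q^C$. Sums over ideals run over integral ideals coprime to $\fq$ unless stated otherwise.

\subsection{The Arakelov ray class group}
Let $I$ be the group of fractional ideals coprime to $\fq$, and let $K_1$ be the group of $\alpha\in K^\times$ that are multiplicatively congruent to $1$ modulo $\fq$. Put
\[
\cG=(I\times K_\infty^\times)\big/\{((\alpha),\alpha^{-1})\colon\alpha\in K_1\}.
\]
For $g=[\fc,y]\in\cG$ let $N(g)=N\fc\cdot N(y)$ and $t=t(g)=\log N(g)$. The kernel $\cG^1$ of $t$ is compact, and $\cG\cong\cG^1\times\R$, where $t\in\R$ corresponds to the scalar $e^{t/n}$. Let $\mathrm{d}g$ be the product of the Haar probability measure on $\cG^1$ and $\mathrm{d}t$.

The map $K_\infty^\times\to\cG$ is open and has discrete kernel, so locally $\mathrm{d}g=\mathrm{d}^\times x/W_0$ for some $W_0>0$. Lemma~\ref{le:Poisson} will show that $W_0=W$. Put
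\[
\Phi(g)=W_0\sum_{[\OK,x]=g}\phi(x),\qquad\Psi=\Phi*\Phi,\qquad\Omega=\Psi*\Psi*\Psi.
\]
These are probability densities, invariant under inversion. They are supported in the identity component of $\cG$ and in $|t|\le n$.

For a function $f$ on ideals, let $\ms f$ be the measure obtained by placing mass $f(\fa)/N\fa$ at $[\fa,1]$ for each $\fa$. Dirichlet convolution corresponds to convolution of these measures. We have $[\fc\fa^{-1},y]=[\OK,x]$ exactly when $\fa=\alpha\fc$ and $x=y/\alpha$ for some $\alpha\in K_1$. Therefore
\begin{equation}\label{eq:unfold}
(\ms f*\Phi)([\fc,y])=W_0\sum_{\alpha\in K_1\cap\fc^{-1}}\frac{f(\alpha\fc)}{N(\alpha\fc)}\,\phi\Big(\frac\alpha y\Big).
\end{equation}
The same holds with $\Omega,\omega$ in place of $\Phi,\phi$.

\subsection{Fourier analysis}
The unitary characters $\chi$ of $\cG$ are the Hecke characters modulo $\fq$. The real ones are trivial on the identity component, and are the real narrow ray class characters. Define $\xi_v\in K_v$ by $\chi([\OK,\exp u])=\exp(i\sum_v\re(\xi_vu_v))$, and put
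\[
M(\chi)=\prod_v(1+|\xi_v|)^{n_v},\qquad\chi_\tau=\chi N^{-i\tau}\quad(\tau\in\R).
\]
Then
\begin{equation}\label{eq:M}
M(\chi\chi')\le M(\chi)M(\chi'),\qquad(1+|\tau|)^n\le M(N^{i\tau})\le(1+2|\tau|)^n .
\end{equation}
Call $\chi$ \emph{reduced} if $M(\chi)\le M(\chi_\tau)$ for all $\tau$. Let $\cX$ contain one reduced extension of each character of $\cG^1$. A real character is the only reduced character among its twists, so it belongs to $\cX$. It also follows that a reduced $\chi$ with $\chi^2=N^{2i\tau}$ is real, since $\chi_\tau$ is real.

For $s=\sigma+i\tau$ put $\widehat f(\chi,s)=\int f(g)\chi(g)e^{-st(g)}\dd g$, and similarly for measures. The inversion and Plancherel formulas are
\[
f(g)=\sum_{\chi\in\cX}\frac{\overline\chi(g)}{2\pi i}\int_{(\sigma)}\widehat f(\chi,s)e^{st}\dd s,\qquad
\sum_{\chi\in\cX}\int_\R|\widehat f(\chi,s)|^2\dd\tau=2\pi\int|f|^2e^{-2\sigma t}\dd g .
\]
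Integrate by parts at each place and use $1+\eta_v|\xi_v|\ge\eta_v(1+|\xi_v|)$. This gives, for every $A\ge1$,
\begin{equation}\label{eq:decay}
|\widehat\Phi(\chi,s)|\le Q^{O_A(1)}M(\chi_\tau)^{-A}\qquad(|\sigma|\le1).
\end{equation}

\subsection{Hecke $L$-functions}
Put $L(s,\chi)=\sum_\fa\chi(\fa)N\fa^{-s}$, where $\chi(\fa)=\chi([\fa,1])$. Let $\chi^*$ be the primitive character inducing $\chi$, of conductor $\mathfrak f\mid\fq$. If $\chi$ is not of the form $N^{i\tau}$, put
\[
\mathcal L(s)=(D\,N\mathfrak f)^{s/2}\prod_v\Gamma_v(s+\kappa_v)\cdot L(s,\chi^*).
\]
Here $\Gamma_v$ is the usual gamma factor, $\re\kappa_v\ge0$ and $|\kappa_v|\le1+|\xi_v|$. For $\chi=1$ we include a further factor $s(s-1)$. By Hecke's functional equation and Hadamard's factorization \cite[Theorem 5.6 and Section 5.10]{IK}, $\mathcal L$ is entire, its zeros $\varrho$ satisfy $0\le\re\varrho\le1$, and
\begin{equation}\label{eq:Hadamard}
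\re\frac{\mathcal L'}{\mathcal L}(s)=\sum_\varrho\re\frac1{s-\varrho}.
\end{equation}
For $\chi=1$ and $1<\sigma\le2$ this gives $-\zeta_K'(\sigma)/\zeta_K(\sigma)\le1/(\sigma-1)+O(\log Q)$. Hence, whenever $z=e^\ell\ge Q$,
\begin{equation}\label{eq:Cheb}
\sum_\fa\frac{\Lambda(\fa)}{N\fa^{1+1/\ell}}\ll\ell,\qquad\sum_{N\fp\le z}\frac{\log N\fp}{N\fp}\ll\ell .
\end{equation}
In \eqref{eq:Cheb} the ideals need not be coprime to $\fq$.

\section{Type I estimates}

We start with a packing bound.

\begin{lemma}\label{le:packing}
Let $\Gamma\subset K_\infty$ be a lattice whose nonzero vectors satisfy $N(\xi)\ge\kappa>0$. Then
\[
\sum_{\xi\in\Gamma}\prod_v(1+|\xi_v|)^{-2n_v}\le C^n\max\{1,1/\kappa\}.
\]
\end{lemma}

\begin{proof}
Every nonzero vector has a coordinate of size at least $\kappa^{1/n}$. So the open polydiscs of radius $\frac12\min\{1,\kappa^{1/n}\}$ about the points of $\Gamma$ are disjoint. The function being summed varies by a factor at most $C^n$ on each of them, and its integral over $K_\infty$ is at most $C^n$.
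\end{proof}

\begin{lemma}\label{le:Poisson}
For all $g\in\cG$,
\[
(\ms1*\Phi)(g)=\rho\big(1+O(Q^Ce^{-t})\big).
\]
Moreover $W_0=W$, $Q^{-C}\le\rho\le Q^C$ and $\Phi\le\ms1*\Phi\le Q^C$.
\end{lemma}

\begin{proof}
Let $g=[\fc,y]$ and $w(x)=\phi(x)/N(x)$, extended by zero to $K_\infty$. By \eqref{eq:unfold}, the left-hand side is $W_0e^{-t}$ times the sum of $w$ over a coset of the lattice $y^{-1}\fq\fc^{-1}$. This lattice has covolume $\sqrt D\,N\fq\,e^{-t}$. Its dual under the trace pairing is $y\fc\fq^{-1}\mathfrak D^{-1}$, where $\mathfrak D$ is the different. So each nonzero dual vector $\xi$ satisfies $N(\eta\xi)\ge\kappa$ with $\kappa=e^t/Q$.

The additive Fourier transform of $w$ equals $1$ at the origin. At a nonzero dual vector, integration by parts bounds it by
\[
C^n\prod_v(1+\eta_v|\xi_v|)^{-3n_v}\le C^n\min\{1,1/\kappa\}\prod_v(1+\eta_v|\xi_v|)^{-2n_v}.
\]
By Lemma~\ref{le:packing} these terms sum to at most $C^n/\kappa$. Poisson summation gives the stated formula with $W_0/(\sqrt D\,N\fq)$ in place of $\rho$. Now
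\[
\int(\ms1*\Phi)e^{-st}\dd g=L(1+s,1)\widehat\Phi(1,s)\qquad(s>0).
\]
Letting $s\to0$ shows that $W_0/(\sqrt D\,N\fq)=\rho$. Taking $s=1$ and keeping only the range $t\ge C\log Q$ gives $\rho Q^{-C}\le e^n\zeta_K(2)\le(2e)^n$. Finally, $\ms1*\Phi$ vanishes for $t<-n$, so $\Phi\le\ms1*\Phi\le\rho Q^C$. Since $\Phi$ has integral $1$ over $|t|\le n$, this also gives $\rho\ge Q^{-C}$.
\end{proof}

As a consequence, for $|\sigma|\le1$,
\begin{equation}\label{eq:PhiL2}
\sum_{\chi\in\cX}\int_\R|\widehat\Phi(\chi,\sigma+i\tau)|^2\dd\tau\le Q^C,\qquad\sum_{\chi\in\cX}\ \sup_{|\re s|\le1}|\widehat\Phi(\chi,s)|^2\le Q^C .
\end{equation}
The first bound follows from Plancherel's formula. For the second, apply Cauchy--Schwarz to the integral over $|t|\le n$, and then Parseval's identity on $\cG^1$ for each $t$.

From now on $\cH$ is one of the groups $\{1\}$ and $\{1,\psi\}$, which coincide if $\psi=1$. Let $d_\cH\ge0$ be the Dirichlet convolution of the characters in $\cH$, and let $\rho_\cH$ be the residue of $\prod_{\chi\in\cH}L(s,\chi)$ at $1$. Put
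\[
m(g)=\sum_{\chi\in\cH}\chi(g),\qquad\gamma(\fp)=1-\prod_{\chi\in\cH}\Big(1-\frac{\chi(\fp)}{N\fp}\Big),
\]
and extend $\gamma$ multiplicatively to squarefree ideals. We have $0<\gamma(\fp)\le\min\{3/4,2/N\fp\}$.

\begin{lemma}[Type I estimate]\label{le:typeI}
We have $\rho_\cH\ge Q^{-C}$. For every squarefree $\fd$ coprime to $\fq$ and every $g\in\cG$,
\[
(\ms{d_\cH1_{\fd\mid\,\cdot}}*\Psi)(g)=\gamma(\fd)\rho_\cH m(g)+O(Q^CN\fd\,e^{-t/2}).
\]
\end{lemma}

\begin{proof}
First let $\fd=\OK$. Write $1_+$ for the indicator function of $t>0$. By Lemma~\ref{le:Poisson}, $\ms1*\Phi=\rho1_++E$ with $|E|\le Q^Ce^{-|t|}$. This settles the case $|\cH|=1$.

Let $|\cH|=2$. As $\psi=1$ on the support of $\Phi$, we have $\ms\psi*\Phi=\psi\cdot(\ms1*\Phi)$. Hence
\[
\ms{d_\cH}*\Psi=(\rho1_++E)*(\rho\psi1_++\psi E).
\]
The character $\psi$ has mean zero on $\cG^1$. This gives $1_+*(\psi1_+)=0$. It also gives $\int\psi Ee^{-st}\dd g=L(1+s,\psi)\widehat\Phi(1,s)$ for small $s>0$, so that $\int\psi E\dd g=L(1,\psi)$. The two mixed terms add up to
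\[
\rho\,(1+\psi(g))\int_{t(h)<t}\psi(h)E(h)\dd h=\rho L(1,\psi)m(g)+O(Q^Ce^{-t/2}).
\]
The last term is $O(Q^C(1+|t|)e^{-|t|})$, which is acceptable.

The quadratic extension $K'/K$ attached to $\psi$ has absolute discriminant at most $D^2N\fq$. Lemma~\ref{le:Poisson} for $K'$, with trivial modulus and all $\eta_v=1$, gives $\rho_{K'}\ge Q^{-C}$. Thus $\rho_\cH\ge\rho_{K'}N\fq^{-2}\ge Q^{-C}$.

To impose divisibility by a further prime $\fp$, we convolve with one minus the inverse of the Euler factor of $\ms{d_\cH}$ at $\fp$. This multiplies each character in $\cH$ by $\gamma(\fp)$. It multiplies a bound of the form $O(e^{-t/2})$ by at most $2N\fp^{-1/2}+N\fp^{-1}\le N\fp$. Doing this for each $\fp\mid\fd$ completes the proof.
\end{proof}

\section{The sieve}

Call an ideal \emph{$z$-rough} if all its prime factors have norm greater than $z$. The following fundamental lemma uses \eqref{eq:Cheb} in place of a bound for the sieve dimension.

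\begin{lemma}\label{le:FL}
Let $z=e^\ell\ge Q$, let $X,E\ge0$, and let $u$ exceed a large constant. Let $(a_\fa)$ be a finitely supported nonnegative sequence such that
\[
\Big|\sum_{\fd\mid\fa}a_\fa-\gamma(\fd)X\Big|\le E\,N\fd
\]
for all squarefree $\fd$ coprime to $\fq$. Then
\[
\sum_{\fa\ z\text{-rough}}a_\fa=\big(1+O(e^{-u})\big)X\prod_{\substack{N\fp\le z\\ \fp\nmid\fq}}(1-\gamma(\fp))+O(Ez^{12u}).
\]
\end{lemma}

\begin{proof}
List the primes in the product as $\fp_1,\dots,\fp_J$ in order of increasing norm. Put $V_j=\prod_{i<j}(1-\gamma(\fp_i))$. Put $w_j=\ell/\log N\fp_j\ge1$ for $j\le J$, and $w_{J+1}=1$.

Sift by $\fp_1,\dots,\fp_{j-1}$ with Selberg's upper bound sieve \cite[Theorem 7.1]{Opera}, whose proof applies unchanged to ideals. We take the weights to be supported on $N\fd\le z^u$; they are bounded by $1$. The main term is the size of the sequence divided by
\[
G_j=\sum_{\substack{\fd\mid\fp_1\cdots\fp_{j-1}\\ N\fd\le z^u}}\ \prod_{\fp\mid\fd}\frac{\gamma(\fp)}{1-\gamma(\fp)}.
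\]
Rankin's trick with exponent $w_j/\ell$, the inequality $e^x-1\le2x$ on $[0,1]$, and \eqref{eq:Cheb} give
\[
0\le1-G_jV_j\le e^{-uw_j}\prod_{i<j}\big(1+\gamma(\fp_i)(N\fp_i^{w_j/\ell}-1)\big)\le e^{-(u-C)w_j}.
\]
Thus $1/G_j\le V_j(1+2e^{-(u-C)w_j})$. For $Y\ge z$ there are at most $\zeta_K(2)Y^2\le Y^3$ ideals of norm at most $Y$. So the remainder is at most $Ez^{8u}$ for the whole sequence, and at most $Ez^{8u+1}$ for the subsequence of multiples of $\fp_j$. Taking $j=J+1$ proves the upper bound.

For the lower bound, sort the ideals that are not rough by the first $\fp_j$ dividing them, and apply the upper bound sieve to each class. Since $1-\sum_{j\le J}\gamma(\fp_j)V_j=V_{J+1}$, the sifted sum is at least
\[
XV_{J+1}-2X\sum_{j\le J}\gamma(\fp_j)V_je^{-(u-C)w_j}-O(Ez^{12u}).
\]
By \eqref{eq:Cheb}, $V_j\le V_{J+1}e^{Cw_j}$. Also $e^{-bw}\le e^{-b}/w$ for $b,w\ge1$. Hence the sum over $j$ is
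\[
\ll e^{-u}V_{J+1}\sum_{j\le J}\gamma(\fp_j)\frac{\log N\fp_j}{\ell}\ll e^{-u}V_{J+1}.\qedhere
\]
\end{proof}

Put $V=V(z)=\rho_\cH\prod_{N\fp\le z,\,\fp\nmid\fq}(1-\gamma(\fp))$. By Lemma~\ref{le:typeI} and \eqref{eq:Cheb},
\begin{equation}\label{eq:Vlow}
V(z)\ge z^{-C}\qquad(z\ge Q).
\end{equation}
Let $\nu$ be the part of $\ms{d_\cH}$ coming from the $z$-rough ideals other than $\OK$. Define
\[
S_0=\nu*\Psi,\qquad S_1=(t\nu)*\Psi*\Psi .
\]

\begin{proposition}\label{prop:rough}
There is a constant $C_1\ge4$ such that the following holds for $\ell\ge C_1\log Q$. The functions $S_0$ and $S_1$ vanish for $t\le\ell/2$, and for $t>0$ we have
\[
S_0(g)=V\big(m(g)+O(e^{-t/(100\ell)})\big),\qquad S_1(g)=V\big(m(g)t+O(\ell e^{-t/(200\ell)})\big).
\]
\end{proposition}

\begin{proof}
The vanishing holds because $\nu$ is supported in $t>\ell\ge2n$.

Let $\ell'\ge\log Q$ and $t\ge C_0\ell'$, with $C_0$ a large constant. Apply Lemma~\ref{le:FL} with $e^{\ell'}$ in place of $z$ and with $u=t/(100\ell')$ to the sequence
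\[
a_\fa=d_\cH(\fa)N\fa^{-1}\Psi(g[\fa,1]^{-1}).
\]
By Lemma~\ref{le:typeI} we may take $X=\rho_\cH m(g)$ and $E=Q^Ce^{-t/2}$. The remainder is $O(Q^Ce^{-0.38t})$. By \eqref{eq:Vlow}, the sum over $e^{\ell'}$-rough ideals is therefore
\[
V(e^{\ell'})\big(m(g)+O(e^{-t/(100\ell')})\big).
\]
Taking $\ell'=\ell$ proves the formula for $S_0$ when $t\ge C_0\ell$. For $\ell/2\le t\le C_0\ell$ take $\ell'=\ell/(2C_0)$, which is allowed if $C_1\ge2C_0$. This gives $0\le S_0\ll V(e^{\ell'})\ll V$ by \eqref{eq:Cheb}, which suffices in this range. For $t\le\ell/2$, including negative $t$, the formula is trivial.

Since $t$ is additive, $S_1=t\cdot(S_0*\Psi)-2S_0*(t\Psi)$. We have $m*\Psi=m$, and $m*(t\Psi)=0$ because $\Psi$ is invariant under inversion. So the formula for $S_1$ follows from that for $S_0$.
\end{proof}

\section{Sifted $L$-functions}

In this section $z=e^\ell$ with $\ell\ge C_1\log Q$. Let $L_z(s,\chi)$ be $L(s,\chi)$ with the Euler factors at all primes of norm at most $z$ removed. Put
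\[
f_1(w)=\frac{w}{w+2}\,L_z(1+w/\ell,1),\qquad f_\chi(w)=L_z(1+w/\ell,\chi),
\]
the latter for $\chi$ not of the form $N^{i\tau}$. These functions are holomorphic for $\re w>-2$.

\begin{lemma}\label{le:upper}
If $\re w\ge1$, then $|f_\chi(w)|\asymp1$. If $\re w\ge-1$ and $M(\chi_\tau)\le z^{8}$, where $\tau=\im w/\ell$, then $f_\chi(w)\ll1$.
\end{lemma}

\begin{proof}
For $\re w\ge1$ we have $|\log L_z|\le\ell^{-1}\sum_\fa\Lambda(\fa)N\fa^{-1-1/\ell}\ll1$.

Let $|\re w|\le1$, $s=1+w/\ell$ and $s'=1+1/\ell+i\tau$. Every zero of $\mathcal L$ satisfies $|s-\varrho|\le|s'-\varrho|$. Integrating \eqref{eq:Hadamard} from $s$ to $s'$ therefore gives $|\mathcal L(s)|\le|\mathcal L(s')|$. On this segment the conductor and the gamma factors have logarithmic derivative
\[
\ll\log(D\,N\fq)+n+\log M(\chi_\tau)\ll\ell .
\]
By \eqref{eq:Cheb} the same bound holds for the logarithmic derivative of $\prod_{N\fp\le z}(1-\chi^*(\fp)N\fp^{-s})$. The segment has length at most $2/\ell$, so $L_z(s,\chi)\ll|L_z(s',\chi)|\ll1$ if $\chi\ne1$. For $\chi=1$ the factor $s(s-1)$ gives instead $|wL_z(s,1)|\ll|1+i\im w|\le|w+2|$.
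\end{proof}

\begin{lemma}\label{le:zeros}
Let $h$ be holomorphic on $|w|\le r$ with $|h|\le A$, and suppose that $|h(x)|\ge x^k/A$ for $0<x\le r$. Then there is $c=c(r,A,k)>0$ such that $h$ has at most $k$ zeros in $|w|\le c$, counted with multiplicity.
\end{lemma}

\begin{proof}
Suppose that there are $k+1$ zeros $w_i$ in $|w|\le c\le r/2$. The maximum principle for $h(w)/\prod_i(w-w_i)$ gives $c^k/A\le|h(c)|\le A(4c/r)^{k+1}$. This is false for small $c$.
\end{proof}

Define $T\ge1$ by $(1+T)^n=z^2$, and call $\chi$ \emph{low} if it is reduced and $M(\chi)\le z$. By \eqref{eq:M}, a low character has $M(\chi_\tau)\le z^4$ for $|\tau|\le T+1$. So Lemma~\ref{le:upper} applies to $\chi$ at such $\tau$, and to $\chi^2$ at $2\tau$.

\begin{lemma}\label{le:ZFR}
There is a constant $0<c_0\le1/200$ with the following property. If $\chi$ is low, $\re w\ge-c_0$, $|\im w|\le\ell T+1$ and $f_\chi(w)=0$, then $\chi=\psi$, $w=(\beta-1)\ell$, and the zero is simple.
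\end{lemma}

\begin{proof}
Any two real characters lie in a group of real characters of order at most $4$. The product of the $L_z(\sigma,\chi)$ over this group is at least $1$ for $\sigma>1$. So the product of the $f_\chi(x)$ is at least $x/3$ for $0<x\le1$. By Lemmas~\ref{le:upper} and~\ref{le:zeros}, there is a constant $0<c_1\le1/2$ such that the $f_\chi$ with $\chi$ real have altogether at most one zero in $|w|\le c_1$. Such a zero is simple, and it is real by symmetry. It is negative, since $f_\chi$ does not vanish on $[0,\infty)$. By uniqueness it comes from $\beta$ and $\psi$.

Let $-x_0+iy$ be any other zero in the stated region, where $0\le x_0\le c_0\le c_1/2$. Either $\chi$ is not real, in which case $\chi^2$ is not of the form $N^{i\tau}$, or else $|y|\ge c_1/2$. In both cases
\[
h(w)=f_1(w)^3\,L_z\Big(1+\frac{w+iy}\ell,\chi\Big)^4L_z\Big(1+\frac{w+2iy}\ell,\chi^2\Big)
\]
is holomorphic and $O(1)$ on $|w|\le c_1/4$. The inequality $3+4\cos\vartheta+\cos2\vartheta\ge0$ gives $|h(x)|\ge(x/3)^3$ for $0<x\le c_1/4$. But $h$ vanishes to order at least $4$ at $-x_0$. This contradicts Lemma~\ref{le:zeros} if $c_0$ is small.
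\end{proof}

Choose $\sigma_0\in\{c_0/4,c_0/2\}$ so that $|(1-\beta)\ell-\sigma_0|\ge c_0/8$.

\begin{lemma}\label{le:lower}
Let $\chi$ be low. Then $|L_z(1+w/\ell,\chi)|\asymp1$ on the segment $\re w=-\sigma_0$, $|\im w|\le\ell T$, and on the segments $-\sigma_0\le\re w\le1$, $\im w=\pm\ell T$.
\end{lemma}

\begin{proof}
If $f_\chi$ has a zero $w_0$ in the region of Lemma~\ref{le:ZFR}, put $f(w)=f_\chi(w)(w+2)/(w-w_0)$. Otherwise put $f=f_\chi$. In that region $f$ has no zeros and $|f|\le C$; near $w_0$ the bound follows from the maximum principle on $|w-w_0|\le1/2$.

Let $|y|\le\ell T$. The function $\log(C/|f|)$ is nonnegative and harmonic in the rectangle $-c_0<\re w<2$, $|\im w-y|<1$, and it is $O(1)$ at $1+iy$. By Harnack's inequality it is $O(1)$ on $[-c_0/2,1]+iy$. Hence $|f|\asymp1$ on the segments in question. On these segments we also have $|w|\asymp|w+2|$ and $|w-w_0|\asymp|w+2|$, which gives the claim.
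\end{proof}

\section{Proof of Theorem~\ref{thm:smooth}}

Let $g=[(a),y/a]$, so that $t=t(g)=\log X$ and $\psi(g)=\psi_a(y)$. Put
\[
\ell=C_2\log Q+\sqrt t,\qquad z=e^\ell,
\]
where the constant $C_2\ge C_1$ is chosen below. Taking $L$ large in terms of $C_2$, we may assume that $t/\ell$ exceeds any given constant.

If $\beta$ exists and $\psi(g)=1$, put $\cH=\{1,\psi\}$ and $\Delta=\min\{1,(1-\beta)\ell\}$. Otherwise put $\cH=\{1\}$ and $\Delta=1$. In both cases $m(g)=|\cH|$. Let $h(s)=\int\phi(x)N(x)^{-s}\dd^\times x$. This function is even, $h(0)=1$, and $\widehat\Phi(\chi,s)=h(s)$ for real $\chi$. The integral in the theorem equals
\[
\mathcal M=1-\psi(g)h(\beta-1)^6e^{(\beta-1)t}.
\]
Since $0<h(\beta-1)^6\le e^{(1-\beta)n}$ and $t-n\ge\ell$, we have $\mathcal M\gg\Delta$. So it suffices to show that $W$ times the sum in the theorem is $\mathcal M+O(\Delta e^{-ct/\ell})$ for some constant $c>0$.

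Put
\[
Z(s,\chi)=\prod_{\chi'\in\cH}L_z(1+s,\chi\chi')=1+\widehat\nu(\chi,s).
\]
The residue of $Z(s,1)$ at $s=0$ is $V$. Thus $\lambda:=V\ell=2\prod_{\chi\in\cH}f_\chi(0)$. The function $\prod_{\chi\in\cH}f_\chi(w)$ is bounded on $|w|\le1$, and it vanishes at $(\beta-1)\ell$ if $\Delta<1$. Cauchy's estimate and \eqref{eq:Vlow} give
\begin{equation}\label{eq:lambda}
z^{-C}\le\lambda\ll\Delta,
\end{equation}
where $C$ does not depend on $C_2$.

Let $P$ be the part of $\ms\Lambda$ coming from $z$-rough ideals. By \eqref{eq:unfold}, with $\pi=a\alpha$, the ideals of prime norm contribute to $(P*\Omega)(g)$ exactly $W$ times the sum in the theorem. Here we use that all ideals which occur have norm at least $e^{t-n}>z$. The other ideals contribute at most
\[
\|\Omega\|_\infty\sum_{\substack{p^j\ge e^{t-n}\\ j\ge2}}\frac{n\log p}{p^j}\ll Q^Ce^{-t/3}\ll\lambda e^{-t/\ell}.
\]
It remains to prove that
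\begin{equation}\label{eq:goal}
(P*\Omega)(g)=\mathcal M+O(\Delta e^{-ct/\ell}).
\end{equation}

The transform of $mP$ is $-Z'/Z$, and that of $t\nu$ is $-Z'$. Also $((mP)*\Omega)(g)=|\cH|(P*\Omega)(g)$, because $m$ is constant on the components of $\cG$. By \eqref{eq:identity} and Fourier inversion,
\begin{equation}\label{eq:split}
|\cH|(P*\Omega)(g)=(S_1*\Psi)(g)+\sum_{\chi\in\cX}\frac{\overline\chi(g)}{2\pi i}\int_{(1/t)}\frac{Z'(Z-1)}{Z}(s,\chi)\,\widehat\Phi(\chi,s)^6e^{st}\dd s .
\end{equation}
The sum and integrals converge absolutely by \eqref{eq:PhiL2}. Proposition~\ref{prop:rough} gives
\begin{equation}\label{eq:first}
(S_1*\Psi)(g)=|\cH|Vt+O(\lambda e^{-t/(200\ell)}).
\end{equation}
For each low $\chi$ we move the part $|\tau|\le T$ of the line of integration to $\re s=-\sigma_0/\ell$. The characters $\chi\chi'$ with $\chi'\in\cH$ are also low. So $|Z|\asymp1$ on the three new segments by Lemma~\ref{le:lower}, and $Z'\ll\ell$ there by Lemma~\ref{le:upper} and Cauchy's estimate.

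\subsection*{The high frequencies}
We first treat the horizontal segments and everything that remains on $\re s=1/t$. On all of these $M(\chi_\tau)\ge z$. This follows from \eqref{eq:M} if $\chi$ is low, and from $\chi$ being reduced otherwise. On $\re s=1/t$, positivity of the coefficients of $Z(s,1)$ and of its logarithm gives
\[
|Z'(s,\chi)|+|(Z'/Z)(s,\chi)|\le2|Z'(1/t,1)|\ll t^2 ,
\]
where the last step uses Lemma~\ref{le:upper} and Cauchy's estimate. Bound four factors $\widehat\Phi$ by \eqref{eq:decay} and the other two by \eqref{eq:PhiL2}. The total contribution is $\ll t^2Q^{O_A(1)}z^{-4A}$.

Since $t\le\ell^2$, we have $t^2\ll z$ and $z^{-1}\le e^{-t/\ell}$. We now choose $A$ large in terms of the exponent in \eqref{eq:lambda}, and then $C_2$ large in terms of $A$. The contribution becomes $O(\lambda e^{-t/\ell})$.

\subsection*{The residues}
For $\chi\in\cH$ we have $Z'-Z'/Z=-V/s^2+1/s+O(1)$ near $0$. Since $h'(0)=0$ and $\chi(g)=1$, these poles contribute $|\cH|(1-Vt)$.

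By Lemma~\ref{le:ZFR}, further poles are crossed only if $(1-\beta)\ell<\sigma_0$. They lie at $s=\beta-1$ for $\chi\in\psi\cH$, and they contribute
\[
-|\cH|\psi(g)h(\beta-1)^6e^{(\beta-1)t}.
\]
If $(1-\beta)\ell>\sigma_0$, this expression is $O(e^{-\sigma_0t/(2\ell)})$ and $\Delta\gg1$, so we may include it anyway. Together with \eqref{eq:first}, the residues therefore give $|\cH|\mathcal M+O(\Delta e^{-ct/\ell})$.

\subsection*{The shifted line}
The transforms of $S_0-Vm1_+$ and $S_1-Vmt1_+$ are
\[
(Z-1)\widehat\Phi^2-1_{\chi\in\cH}\frac Vs\qquad\text{and}\qquad-Z'\widehat\Phi^4-1_{\chi\in\cH}\frac V{s^2}.
\]
This is clear for $\re s>0$. By Proposition~\ref{prop:rough} and analytic continuation it holds for $\re s>-1/(200\ell)$. We apply Plancherel's formula on the line $\re s=-\sigma_0/\ell$, where $c_0/4\le\sigma_0\le1/400$, and estimate the terms $V/s$ and $V/s^2$ directly. Proposition~\ref{prop:rough} gives
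\[
\sum_{\chi\in\cX}\int_\R|(Z-1)\widehat\Phi^2|^2\dd\tau\ll V^2\ell,\qquad\sum_{\chi\in\cX}\int_\R|Z'\widehat\Phi^4|^2\dd\tau\ll V^2\ell^3 .
\]
Since $1/Z\ll1$ on the shifted segments, Cauchy--Schwarz bounds their total contribution by
\[
O(V^2\ell^2e^{-\sigma_0t/\ell})=O(\lambda^2e^{-\sigma_0t/\ell}).
\]
By \eqref{eq:lambda}, every error is $O(\Delta e^{-ct/\ell})$. This proves \eqref{eq:goal} and the theorem. \qed

\section{Proof of Theorem~\ref{thm:convex}}

Theorem~\ref{thm:smooth} says nothing about points of small norm, so we bound these separately.

\begin{lemma}\label{le:small}
Let $X=N(R)$ and $Y\ge1$. The number of nonzero $\alpha\in\OK\cap\DD(0,R)$ with $N(\alpha)\le Y$ is at most $C^n(XY)^{1/2}$. So is the integral of $1+N(x)^{\beta-1}$ over the set of $x\in\DD(0,R)$ with $N(x)\le Y$.
\end{lemma}

\begin{proof}
The integrand is at most $2(Y/N(x))^{1/2}$, which gives the second claim. For the first, define integers $j_v\ge0$ by $2^{-j_v-1}R_v<|\alpha_v|\le2^{-j_v}R_v$, and put $X_j=X\prod_v2^{-j_vn_v}$. Then $1\le X_j\le2^nY$. Divide the $v$th coordinate by $2^{-j_v}R_v$ and apply Lemma~\ref{le:packing} with $\kappa=1/X_j$. It shows that each $j$ arises from at most $C^nX_j\le C^n(2^nYX_j)^{1/2}$ elements. Now sum over $j$.
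\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Put $\delta=\exp(-\sqrt{(\log X)/n})$ and $\eta_v=\delta r_v/(nR_v)$. Then
\[
\log Q\le\log Q_1+\sqrt{n\log X}.
\]
Since $n\le\log Q_1$, for large $L$ Theorem~\ref{thm:smooth} applies to every $y$ with $N(y)\ge X^{1/2}$. For a suitable $c$, its relative error and $\delta$ are both $O(\eps_1)$. On the support of $\omega$ we have $|\log N(x)|\le\delta$.

Let $\cB^\pm$ be the dilates of $\cB$ about $y_0$ by the factors $1\pm\delta/n$. Their volumes are $(1+O(\delta))\vol\cB$. By convexity,
\[
\cB^-+\DD(0,\delta r/n)\subseteq\cB,\qquad\cB+\DD(0,\delta r/n)\subseteq\cB^+ .
\]
So multiplication by a point of the support of $\omega$ maps $\cB^-$ into $\cB$, and $\cB$ into $\cB^+$.

Let $\mathcal Y^\pm=\{y\in\cB^\pm\colon N(y)\ge X^{1/2}\}$. Integrating Theorem~\ref{thm:smooth} over $\mathcal Y^\pm$ against $\mathrm{d}y$ gives
\[
\sum_{\pi\equiv a\Mod\fq}k^\pm(\pi)\log N(\pi)=\frac1W\int_{\mathcal Y^\pm}\big(1-\psi_a(y)N(y)^{\beta-1}+O(\eps_1)\big)\dd y,
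\]
where $k^\pm(\pi)=\int1_{\mathcal Y^\pm}(\pi/x)\omega(x)N(x)^{-1}\dd^\times x\ge0$. We have $k^-\le(1+O(\delta))1_\cB$. Also $k^+(\pi)=1+O(\delta)$ if $\pi\in\cB$ and $N(\pi)\ge eX^{1/2}$.

This gives both inequalities in the theorem, apart from the part of the sum and of the integral where the norm is at most $eX^{1/2}$. By Lemma~\ref{le:Poisson} with all $\eta_v=1$, we have $Q_1^{-C}\le W\le Q_1^C$. Lemma~\ref{le:small} therefore bounds these parts by $Q_1^CX^{3/4}\log X$. Since $\vol\cB\ge X/Q_1$ and $\eps_1\ge X^{-c}$, this is $O(\eps_1\vol\cB/W)$ when $L$ is large and $c$ is small.
\end{proof}

\section{Prime resultants}

\subsection{Proof of Theorem~\ref{thm:res}}
Put $B=3kn\|F\|$, $K=\Q(\theta)$ and $\fq=kF'(\theta)\OK$. We use Landau's inequality $\prod_v\max\{1,|\theta_v|\}^{n_v}\le\|F\|$. Together with $|F'(\theta_v)|\le n\|F\|\max\{1,|\theta_v|\}^{n-1}$, it gives
\[
D\le N\fq=k^n|\disc F|\le B^{2n}.
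\]

Let $\cB$ be the image of the real coefficient cube $[-H,H]^n$ under $G\mapsto(G(\theta_v))_v$. Its volume is $(2H)^n[\OK:\Z[\theta]]\sqrt D$. If $\vartheta$ is a complex root of $F=\sum_iF_ix^i$, then the coefficient of $x^j$ in $F(x)/(x-\vartheta)$ is
\[
\sum_{i>j}F_i\vartheta^{i-j-1}=-\sum_{i\le j}F_i\vartheta^{i-j-1}.
\]
Using the first expression for $|\vartheta|\le1$ and the second for $|\vartheta|>1$, we see that it has size at most $\|F\|$. Lagrange interpolation now shows that $\DD(0,r)\subseteq\cB\subseteq\DD(0,R)$, where
\[
r_v=\frac{H|F'(\theta_v)|}{n\|F\|},\qquad R_v=nH\max\{1,|\theta_v|\}^{n-1}.
\]
We have $N(r)\ge(H/B)^n$ and $H^n\le X=N(R)\le(BH)^n$. Hence $Q_1\le B^{7n}$ in Theorem~\ref{thm:convex}, and $\eps_1\le\exp(-c'\sqrt u)$ for a constant $c'>0$.

Since $F'(\theta)\OK\subseteq\Z[\theta]$, the set $G_0(\theta)+k\Z[\theta]$ is a union of $[k\Z[\theta]:\fq]$ classes modulo $\fq$. Let $\mathcal S$ be the set of those classes that are coprime to $\fq$. It is nonempty: take $G\equiv G_0\Mod k$ with $G\equiv1\Mod p$ for every prime $p\mid N\fq$ not dividing $k$. Applying Theorem~\ref{thm:least} with $a\in\mathcal S$, $y=r/2$ and all $\eta_v=1$, we obtain $\mathcal N(H)>0$.

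By the Chinese remainder theorem, for $Y\ge N\fq$,
\[
\prod_{p\le Y}\delta_p=\frac{|\mathcal S|}{[k\Z[\theta]:\fq]}\prod_{p\le Y}\ \prod_{\substack{\fp\mid p\\ \fp\nmid\fq}}\Big(1-\frac1{N\fp}\Big).
\]
Let $Y\to\infty$ with $K$ fixed. Mertens' theorem in $K$ and in $\Q$, followed by Lemma~\ref{le:Poisson}, gives
\begin{equation}\label{eq:sing}
\fS=\frac{|\mathcal S|}{\rho\,[k\Z[\theta]:\fq]}\ge B^{-Cn}.
\end{equation}
In particular $|\mathcal S|\vol\cB/W=\fS(2H/k)^n$.

By Lemma~\ref{le:small}, $\int_\cB N(x)^{\beta-1}\dd x\le X^{-(1-\beta)/2}\vol\cB+C^nX^{3/4}$. An element of prime norm that is not coprime to $\fq$ has norm at most $N\fq\le X^{1/2}$, so there are at most $C^nX^{3/4}$ such elements in $\cB$. Summing Theorem~\ref{thm:convex} over $a\in\mathcal S$ therefore gives
\[
\sum_G\log|\Res(F,G)|=\big(1+O(1/u+H^{-(1-\beta)n/2})\big)\fS\,(2H/k)^n,
\]
where $G$ runs over the polynomials counted by $\mathcal N(H)$.

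It remains to remove the logarithm. Put $Y=H^nB^{-C_3n}u^{-4}$ with $C_3$ a large constant; then $Y\ge1$ for large $u$. By Lemma~\ref{le:small} and \eqref{eq:sing}, at most $\fS(2H/k)^n/(un\log H)$ of our polynomials have $|\Res(F,G)|\le Y$. The others have $Y<|\Res(F,G)|\le(BH)^n$, so that
\[
\log|\Res(F,G)|=\Big(1+O\Big(\frac{\log u}u\Big)\Big)n\log H .
\]
This proves \eqref{eq:res}. \qed

\subsection{Proof of Corollary~\ref{cor:SV}}
Take $F=x^n+1$, $k=2$ and $G_0=1$. Then $\fq=(2n)$, and \eqref{eq:sing} gives $\fS=1/\rho=2/\rho_K$. The resultant is positive because $K$ is totally complex, and there are $H^n(1+O(n/H))$ polynomials $G$ to choose from. So we only need to bound $\beta$ and $\rho_K$.

Stark \cite[Lemma 10]{Stark} proved that there is a constant $c>0$ with the following property. Let $K'\ne\Q$, of absolute discriminant $D'$, be obtained from $\Q$ by a tower of normal extensions. Then any zero of $\zeta_{K'}$ in $[1-c/\log D',1)$ is a zero of the zeta function of a quadratic subfield of $K'$.

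We apply this to the class field $K'$ of $\psi$, which has degree at most $2$ over $K$ and satisfies $\log D'\ll n\log n$. Only the prime $2$ ramifies in $K'$, so its quadratic subfields are among $\Q(i)$ and $\Q(\sqrt{\pm2})$. The real zeros of these three zeta functions are bounded away from $1$. Hence $1-\beta\gg1/(n\log n)$, and $H^{-(1-\beta)n/2}\ll1/u$. This proves the asymptotic formula.

Finally, take trivial modulus, all $\eta_v=1$ and $\ell=C_1\log Q\asymp n\log n$. Lemma~\ref{le:upper} gives $f_1(0)\ll1$, that is,
\[
\rho_K\ll\frac1\ell\prod_{N\fp\le e^\ell}\Big(1-\frac1{N\fp}\Big)^{-1}.
\]
Every prime ideal except the one above $2$ has norm $\equiv1\Mod{2n}$, and each norm occurs at most $n$ times. So the primes of norm at most $n^4$ contribute $O(\log n)$ to $\sum1/N\fp$. Those whose norm is larger and not prime contribute $O(1)$. By the Brun--Titchmarsh inequality, those of prime norm in $(n^4,e^\ell]$ contribute $O(\log\ell)=O(\log n)$. Hence $\rho_K\le n^{O(1)}$. \qed

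\end{document}
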